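\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\title{The $p$-Laplace and $p$-Stokes systems with data\\ below the duality exponent, or measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $p$-Laplace equation, the $p$-Laplace system and the $p$-Stokes system are studied with right-hand side $\dv F$, where $F\in L^{r/(p-1)}$, $\max\{1,p-1\}<r<p$ and $p\ne2$. Under periodic boundary conditions, a solution in $W^{1,r}$ obeying the Calder\'on--Zygmund estimate is shown to exist for every $F$, for all exponents $r$ in this range but exactly one. At the exceptional exponent, generic data admit no solution. The solvability of the $p$-Stokes system with a measure as datum follows.
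\end{abstract}

\noindent{\it Keywords:} $p$-Laplacian, $p$-Stokes system, very weak solutions, measure data, Iwaniec's conjecture, quasiconvexity.

\section{Introduction}

This paper deals with the solvability of quasilinear elliptic equations and systems whose right-hand side does not act on the natural energy space. For a single equation with an integrable function or a measure as datum, an extensive theory has grown out of \cite{BG,BBGGPV}. See \cite{CM} for operators with Orlicz growth, and \cite{DKM} for a recent uniqueness theorem. That theory relies on truncating the solution. Truncations can be adapted to the $p$-Laplace system \cite{DHM}, but they are not compatible with symmetric gradients. Even for one equation, they do not handle general data in divergence form.

The problems to be discussed are
\begin{equation}\label{lap}
-\dv(|\nabla u|^{p-2}\nabla u)=-\dv F,
\end{equation}
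where $u$ takes values in $\R^N$, $N\ge1$, and the $p$-Stokes system
\begin{equation}\label{sto}
-\dv(|\D u|^{p-2}\D u)+\nabla\pi=-\dv F,\qquad \dv u=0,
\end{equation}
where $\D u$ is the symmetric gradient of an $\R^n$-valued function. Throughout, $n\ge2$, $1<p<\infty$ and $p'=p/(p-1)$. If $F\in L^{p'}$, both problems are uniquely solvable in $W^{1,p}$. For $F\in L^{r/(p-1)}$, homogeneity suggests a solution in $W^{1,r}$ such that
\begin{equation}\label{CZ}
\int|\nabla u|^r\,dx\le C\int|F|^{\frac r{p-1}}\,dx .
\end{equation}

For \eqref{lap} and $r\ge p$, this is proved in \cite{Iw,DM}. A well-known conjecture of Iwaniec \cite{Iw,IS} predicts that the theory extends to every $r>p_0$, where
\[p_0=\max\{1,p-1\}.\]
When $r$ is slightly smaller than $p$, regularity and estimates are established in \cite{IS,Le} and existence in \cite{BS}; see \cite{MS} for fluid models. Every $r>1$ is allowed for certain operators with quadratic growth \cite{BDS,BBS}. On the other hand, if $p\neq 2$ and $r$ is close to $p_0$, Colombo and Tione \cite{CT} constructed $W^{1,r}$ solutions to the homogeneous equation with infinite energy, and Schikorra \cite{Sc} showed that weak solutions violate \eqref{CZ}. These examples disprove uniqueness and the a priori estimate. They leave open the question of existence: does every $F\in L^{r/(p-1)}$ admit \emph{some} solution in $W^{1,r}$?

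We answer this question, for both \eqref{lap} and \eqref{sto}, under periodic boundary conditions. For $p\ne2$ there is a number $r_*\in(p_0,p)$ such that a solution satisfying \eqref{CZ} exists for all data if $r\ne r_*$, whereas generic data admit no solution if $r=r_*$. The existence statement also holds in $\R^n$. As a consequence, the $p$-Stokes system with a measure on the right-hand side is solvable in the Sobolev spaces familiar from the scalar theory, for every $p>2-\frac1n$. To our knowledge, this was not known in that range.

The proof distinguishes two cases, according to whether a certain quasiconvex envelope vanishes. If it does, any error in the equation can be removed by fine oscillations, and a solution is produced by convex integration. If it does not, the a priori estimate holds for all larger exponents up to $p$. The latter implication is the main new point. When $p>2$, a large oscillating solution stiffens the medium, so that an additional mean stress can be carried with almost no mean gradient. Any such solution therefore forces the envelope to vanish. The case $p<2$ is dual.

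Several tools are borrowed. Convex integration with unbounded gradients is developed in \cite{AFS,CT}. Envelopes of distance functions are related to $L^p$ coercivity in \cite{YZ}. Lipschitz truncation is used below the natural exponent in \cite{Le}, and Lemma \ref{one} adapts an idea of \cite{KK}. The behavior at $r_*$ resembles that of Beltrami operators at their critical exponents \cite{AIS,PV}.

Let us point out what is not achieved here. The value of $r_*$ is not computed, and uniqueness for unbounded data is not addressed. When $r>r_*$, the Dirichlet problem is only treated for \eqref{lap} in a cube. Homogeneity is essential to our method, so operators with Orlicz growth are not covered.

\section{Function spaces}\label{spaces}

\subsection{Fields subject to differential constraints}\label{constraints}

Let $\T=\R^n/\mathbb Z^n$. Integrals with no specified domain are taken over $\T$, and $\bar z=\int z$. We treat two cases at once.
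\begin{itemize}
\item[(L)] $V=\R^{N\times n}$ and $\D u=\nabla u$.
\item[(S)] $V$ is the space of symmetric trace-free $n\times n$ matrices, $\D u$ is the symmetric gradient, and all solutions and test functions are divergence free.
\end{itemize}
For $k\in\R^n\setminus\{0\}$ and $\nu=k/|k|$, define an orthogonal projection $P(k)$ of $V$ by
\[
P(k)\xi=\xi\nu\otimes\nu\ \text{ in (L)},\qquad
P(k)\xi=\xi\nu\otimes\nu+\nu\otimes\xi\nu-2(\xi\nu\cdot\nu)\,\nu\otimes\nu\ \text{ in (S)}.
\]
Let $1<r<\infty$. By the Mikhlin multiplier theorem, $\xi\in L^r(\T,V)$ has the form $\D u$, with $u\in W^{1,r}$, if and only if $\bar\xi=0$ and $P(k)\hat\xi(k)=\hat\xi(k)$ for $k\ne0$. In this case $\|\nabla u\|_r\le C\|\xi\|_r$. A field $\tau$ is orthogonal to $\D\varphi$ for all test functions $\varphi$ if and only if $P(k)\hat\tau(k)=0$ for $k\ne0$.

Let $\Pi$ stand for either $P$ or $I-P$, and set $\mathbb P(k)(\xi,\tau)=(\Pi(k)\xi,\tau-\Pi(k)\tau)$. Since $|k|^4\mathbb P(k)$ is a homogeneous polynomial, it is the symbol of a fourth-order differential operator $\B$, where $|k|^4$ is the symbol of $\Delta^2$. A field $z=(\xi,\tau)$ with values in $V\times V$ is called \emph{admissible} if $\B z=\Delta^2z$ in the sense of distributions. Every field $\B\psi$ is admissible. On $\T$, admissibility means that $\mathbb P(k)\hat z(k)=\hat z(k)$ for $k\ne0$, and then $z=\bar z+\B\Delta^{-2}(z-\bar z)$. If $\psi\in C_c^\infty(\Omega)$, one component of $\B\psi$ is $\D u$, where $u\in C_c^\infty(\Omega)$ is a third-order derivative expression in $\psi$. The other component is orthogonal to every $\D\varphi$.

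Let $\Lambda\subset V$ consist of the matrices $\e_i\otimes\e_j$ in case (L), and of
\[\e_i\otimes\e_j+\e_j\otimes\e_i,\qquad \e_i\otimes\e_i-\e_j\otimes\e_j\qquad(i\ne j)\]
in case (S). This set spans $V$. For every $a\in\Lambda$,
\begin{equation}\label{wave}
\Pi(k)a=a\quad\text{and}\quad\Pi(k')a=0\qquad\text{for some }k,k'\in\mathbb Z^n\setminus\{0\}.
\end{equation}
Indeed, $k$ and $k'$ can be found among the vectors $\e_l$ and $\e_i+\e_j$.

Finally, let $\mathcal G$ be the group of the isometries $\xi\mapsto R\xi S^T$ of $V$, with $R,S$ orthogonal and $R=S$ in case (S). Such a map intertwines $\Pi(k)$ and $\Pi(Sk)$.

\subsection{Pairs with different integrability}\label{pairs}

In this subsection, and in Section \ref{prel}, we assume that $p>2$. Set $A(\xi)=|\xi|^{p-2}\xi$ and $K=\{(\xi,A(\xi)):\xi\in V\}$. Recall that
\begin{equation}\label{mono}
\begin{split}
(A(\xi+\eta)-A(\xi))\cdot\eta&\ge c\,(|\xi|^{p-2}|\eta|^2+|\eta|^p),\\
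|A(\xi+\eta)-A(\xi)|&\le C(|\xi|+|\eta|)^{p-2}|\eta| .
\end{split}
\end{equation}
Given $q\in[1,p']$, we write $r=q(p-1)$ and $X_q=L^r\times L^q$. For $z=(\xi,\tau)$ and $t>0$, define
\[
[z]=|\xi|^{p-1}+|\tau|,\quad d(z)=\tau-A(\xi),\quad E_q(z)=|d(z)|\,[z]^{q-1},\quad \delta_tz=(t\xi,t^{p-1}\tau).
\]
We call $d(z)$ the \emph{defect} of $z$. The dilations $\delta_t$ preserve admissibility, $E_q(\delta_tz)=t^rE_q(z)$, and
\begin{equation}\label{size}
|d(z)|\le[z]\le|d(z)|+2|\xi|^{p-1}.
\end{equation}
By continuity and homogeneity, $|d(z+z')-d(z)|\le\eps[z]+C_\eps[z']$ for every $\eps>0$, and a similar inequality holds for $E_q$. Hence $d:X_q\to L^q$ and $z\mapsto\int E_q(z)$ are uniformly continuous on bounded subsets of $X_q$. This will be used without further mention.

We need the following form of Lipschitz truncation, a consequence of the Whitney extension theorem (see \cite{Liu} and \cite[Chapter 3]{Zi}). For $\psi\in C^\infty(\T)$, let $\mathcal M\psi$ be the Hardy--Littlewood maximal function of $\sum_{j\le4}|\nabla^j\psi|$. For every $\lambda>0$ there is a function in $W^{4,\infty}(\T)$, of norm at most $C\lambda$, that agrees with $\psi$ on $\{\mathcal M\psi\le\lambda\}$.

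Let $z$ be smooth and admissible on $\T$, with $\bar z=0$. Write $\Delta^{-2}z=(\psi_1,\psi_2)$, and set $H=\mathcal M\psi_1+(\mathcal M\psi_2)^{1/(p-1)}$. The multiplier and maximal theorems give
\begin{equation}\label{H}
[z]\le CH^{p-1},\qquad \int H^{r}\le C\int[z]^q\quad\text{for }q>1,
\end{equation}
with constants locally bounded in $q$. Truncate $\psi_1$ at level $\lambda$ and $\psi_2$ at level $\lambda^{p-1}$, and apply $\B$. The result is an admissible field $z_\lambda$ such that
\begin{equation}\label{trunc}
\bar z_\lambda=0,\qquad[z_\lambda]\le C\lambda^{p-1},\qquad z_\lambda=z\ \text{ a.e. in }\{H\le\lambda\}.
\end{equation}

\section{Main results}\label{main}

Only the orthogonal projection of $F$ onto $V$ is seen by test functions, so $F$ is assumed to take values in $V$.

\begin{definition}\label{sol}
Let $r>p_0$ and $F\in L^{r/(p-1)}(\T,V)$. A function $u\in W^{1,r}(\T)$ with $\bar u=0$ is called a \emph{$W^{1,r}$ solution} if
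\begin{equation}\label{weak}
\int|\D u|^{p-2}\D u\cdot\D\varphi=\int F\cdot\D\varphi
\end{equation}
for every smooth periodic $\varphi$. In case (S), $u$ and $\varphi$ are divergence free. The unique $W^{1,p}$ solution, which exists if $F\in L^{p'}$, is called the \emph{weak solution}.
\end{definition}

Our principal result describes all the exponents below $p$ for which the problem is solvable.

\begin{theorem}\label{exist}
Let $1<p<\infty$, $p\ne2$. In each of the cases {\rm(L)} and {\rm(S)} there exists $r_*\in(p_0,p)$, depending only on $p$ and on the dimensions, with the following properties.

{\rm(i)} If $r\in(p_0,p)$ and $r\ne r_*$, then every $F\in L^{r/(p-1)}(\T,V)$ admits a $W^{1,r}$ solution satisfying \eqref{CZ}, with $C$ independent of $F$.

{\rm(ii)} The functions $F$ that admit a $W^{1,r_*}$ solution form a meagre subset of $L^{r_*/(p-1)}(\T,V)$.
\end{theorem}

The solutions behave differently on the two sides of $r_*$.

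\begin{theorem}\label{regimes}
Let $p$ and $r_*$ be as above, let $r\in(p_0,p)$ and let $F\in L^{r/(p-1)}(\T,V)$.

{\rm(i)} If $r>r_*$, every $W^{1,r}$ solution satisfies \eqref{CZ}. If bounded functions $F_j$ converge to $F$ in $L^{r/(p-1)}$, a subsequence of the corresponding weak solutions converges to a $W^{1,r}$ solution, weakly in $W^{1,r}$ and with gradients converging a.e.

{\rm(ii)} If $r\ge r_*$ and $F$ is bounded, the weak solution is the only $W^{1,r}$ solution.

{\rm(iii)} If $r<r_*$, there are infinitely many $W^{1,r}$ solutions.
\end{theorem}

\begin{remark}
Thus $r_*$ is the supremum of the exponents $r$ for which the problem with $F=0$ has a nonzero $W^{1,r}$ solution, and this supremum is not attained. In case (L), the inequalities $r_*>p_0$ and $r_*<p$ reflect the results of \cite{CT} and \cite{IS,Le}, respectively. They are proved again below, in both cases.
\end{remark}

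Our result on measure data reads as follows.

\begin{corollary}\label{meas}
Let $2-\frac1n<p\le n$, and let $\mu$ be a finite $\R^n$-valued measure on $\T$ with $\mu(\T)=0$. For every $r\in\big(p_0,\frac{n(p-1)}{n-1}\big)$ there exists a divergence-free function $u\in W^{1,r}(\T,\R^n)$ such that
\[
\int|\D u|^{p-2}\D u\cdot\D\varphi=\int\varphi\cdot d\mu
\]
for all smooth divergence-free $\varphi$, and $\|\nabla u\|_{L^r}^{p-1}\le C|\mu|(\T)$. Here $\D$ is the symmetric gradient.
\end{corollary}

The solution may depend on $r$. If $r_*\ge\frac{n(p-1)}{n-1}$, it is obtained by convex integration, and not by regularizing $\mu$.

We close this section with other domains. Test functions in \eqref{weak} now have compact support.

\begin{theorem}\label{domains}
Let $p\ne2$, $r\in(p_0,p)$ and $r\ne r_*$. Every $F\in L^{r/(p-1)}(\R^n,V)$ admits a solution $u\in W^{1,r}_{\rm loc}(\R^n)$ satisfying \eqref{CZ} on $\R^n$. The same is true in a bounded open set $\Omega$, with $u\in W^{1,r}_0(\Omega)$, if either $r<r_*$, or $\Omega$ is a cube and {\rm(L)} is in force.
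\end{theorem}

\section{Preliminary estimates}\label{prel}

Recall that $p>2$ and $r=q(p-1)$ in this section. For a continuous function $\Phi:V\times V\to\R$, bounded below, set
\[
Q\Phi(z_0)=\inf\Big\{\int\Phi(z_0+\zeta):\ \zeta\text{ is smooth and admissible on }\T,\ \bar\zeta=0\Big\}.
\]
The first lemma is standard \cite{FM,Ra}. A proof is included for completeness.

\begin{lemma}\label{env}
{\rm(i)} The infimum is unchanged if $\zeta=\B\psi$ with $\psi\in C_c^\infty((0,1)^n)$. It is also unchanged if $\zeta=\B\psi$ with $\psi$ smooth and periodic with respect to any lattice, the integral being replaced by the mean value.

{\rm(ii)} One has $Q\Phi(\bar z)\le\int Q\Phi(z)\le\int\Phi(z)$ for every bounded admissible $z$ on $\T$. If $\Phi\le C(1+[\,\cdot\,]^{p'})$, the same holds for admissible $z\in X_{p'}$.

{\rm(iii)} $Q\Phi$ is convex along the directions $(a,0)$ and $(0,a)$, $a\in\Lambda$. Its Lipschitz constant on $\{|z|\le R\}$ is at most $C/R$ times its oscillation on $\{|z|\le2R\}$.
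\end{lemma}

\begin{proof}
Let $\psi$ be smooth and periodic, and let $\chi\in C_c^\infty((0,1)^n)$, $0\le\chi\le1$. Then
\[\B\big(j^{-4}\chi(x)\psi(jx)\big)=\chi(x)(\B\psi)(jx)+O(1/j).\]
Letting $j\to\infty$, and then $|\{\chi\ne1\}|\to0$, proves (i).

Let $z$ be smooth and admissible, and let $\Theta\in C(\T)$ satisfy $\Theta>Q\Phi(z)$. For each $x$, choose $\psi_x\in C_c^\infty((0,1)^n)$ with $\int\Phi(z(x)+\B\psi_x)<\Theta(x)$. If $U$ is a small cube close to $x$, and $\zeta_U$ is the copy of $\B\psi_x$ rescaled to $U$, then $\int_U\Phi(z+\zeta_U)<\int_U\Theta$. By compactness, this can be done on all cubes of a fine grid. Thus $Q\Phi(\bar z)\le\int\Theta$. Since $Q\Phi$ is upper semicontinuous, (ii) follows for smooth $z$.

By \eqref{wave}, the fields $z_0+h(k\cdot x)(a,0)$ and $z_0+h(k'\cdot x)(0,a)$ are admissible for every smooth $1$-periodic $h$. Let $h$ converge boundedly to a two-valued function. Then (ii) and upper semicontinuity yield the convexity in (iii). The Lipschitz bound follows because these directions span $V\times V$. The remaining cases of (ii) are obtained by mollification.
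\end{proof}

An exponent $q\in[1,p')$ will be called \emph{flexible} if $QE_q\equiv0$, and \emph{rigid} otherwise. Note that $QE_q(\delta_tz)=t^rQE_q(z)$.

\begin{lemma}\label{positive}
If $q$ is rigid, there exists $c>0$ such that $QE_q(0,\tau)\ge c|\tau|^q$ for all $\tau\in V$.
\end{lemma}

\begin{proof}
Let $f=QE_q$ and $\mathcal C=\{\tau:f(0,\tau)=0\}$. We assume that $\mathcal C\ne\{0\}$ and show that $f\equiv0$. By Lemma \ref{env}, $\mathcal C$ is a cone, invariant under $\mathcal G$, and it contains every segment parallel to an element of $\Lambda$ with endpoints in $\mathcal C$. In particular, it contains a nonzero diagonal matrix.

In case (L), changing the sign of one diagonal entry and taking the midpoint replaces that entry by $0$. We thus reach a matrix with one nonzero entry. In case (S), suppose that at least three entries are nonzero, and pick two of them, $\alpha>0>\beta$. The pair $(\alpha+\beta,0)$ lies between $(\alpha,\beta)$ and $(\beta,\alpha)$, so the number of nonzero entries can be decreased until two are left. In both cases, invariance gives $\pm\Lambda\subset\mathcal C$.

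Fix $(\xi,\tau)$ and $a\in\Lambda$. By homogeneity and local Lipschitz continuity,
\[
f(\xi,\tau\pm ta)=t^qf\big(t^{-\frac1{p-1}}\xi,\ t^{-1}\tau\pm a\big)\le Ct^{q-\frac1{p-1}}\qquad\text{for }t\ge1 .
\]
The last exponent is smaller than $1$, since $q<p'$. A convex function on $\R$ with sublinear growth is constant. Hence $f(\xi,\cdot)$ is constant, and equal to $f(\xi,A(\xi))=0$.
\end{proof}

\begin{lemma}\label{one}
The exponent $q=1$ is flexible.
\end{lemma}

\begin{proof}
Let $a$ be a unit multiple of an element of $\Lambda$. Set $h(s,t)=QE_1(sa,ta)$ and $c=h(0,1)$. The function $h$ is convex in each variable and $h(1,1)=0$. Hence $h(-s,1)\ge(1+s)c$ for $s>0$. On the other hand,
\[h(-s,t)/t=h(-st^{-1/(p-1)},1)\to c\qquad\text{as }t\to\infty.\]
By convexity, $h(-s,1)\le h(-s,0)+c\le s^{p-1}+c$. Thus $cs\le s^{p-1}$ for all $s>0$, and $c=0$ because $p>2$. Now apply Lemma \ref{positive}.
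\end{proof}

The next lemma shows that, at a flexible exponent, the defect can be halved at a proportional cost.

\begin{lemma}\label{half}
The set of flexible exponents is relatively open in $[1,p')$. If $q$ is flexible, there exists $\kappa>0$ such that for every $z_0\in V\times V$ one can find $\zeta=\B\psi$, $\psi\in C_c^\infty((0,1)^n)$, satisfying
\begin{equation}\label{halving}
\int\big(E_q(z_0+\zeta)+\kappa[\zeta]^q\big)\le\tfrac12E_q(z_0).
\end{equation}
\end{lemma}

\begin{proof}
We prove \eqref{halving} assuming only that
\begin{equation}\label{small}
QE_q<\eps_0\quad\text{on }\{|z|\le4\},
\end{equation}
for a small $\eps_0$ independent of $q$. By compactness, \eqref{small} is witnessed by finitely many smooth fields $\zeta$.

If $z_0\in K$, take $\zeta=0$. Otherwise, by dilation, we may suppose that $[z_0]=1$. Let $z_0=(\xi_0,\tau_0)$, $z_1=(\xi_0,A(\xi_0))$ and $\Phi(z)=E_q(z)+\kappa[z-z_0]^q$. If $\kappa$ is small enough, independently of $z_0$, the same finitely many fields show that $0\le Q\Phi\le2\eps_0$ on $\{|z|\le4\}$. Both $z_0$ and $z_1$ lie in $\{|z|\le2\}$, and $|z_0-z_1|=E_q(z_0)\le1$. By Lemma \ref{env}(iii),
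\[
Q\Phi(z_0)\le\Phi(z_1)+C\eps_0|z_0-z_1|\le(\kappa+C\eps_0)E_q(z_0)<\tfrac12E_q(z_0),
\]
provided that $\eps_0$ and $\kappa$ are small. This gives \eqref{halving}.

In particular, $QE_q\le\frac12E_q$. Lemma \ref{env}(ii) then yields $QE_q\le\frac12QE_q$. Thus \eqref{small} is equivalent to flexibility. Being witnessed by finitely many bounded fields, it is an open condition on $q$.
\end{proof}

We now turn to rigid exponents. The basic tool is the removal of a part of the defect through a correction with finite energy. Define
\[\gamma(\xi,G)=\min\{|G|^{p'},\,|\xi|^{2-p}|G|^2\},\]
with $\gamma(0,G)=|G|^{p'}$. One has $\gamma(\xi,G+G')\le C\gamma(\xi,G)+C\gamma(\xi,G')$. Moreover, distinguishing the cases $|\xi|\ge\lambda$ and $|\xi|<\lambda$, one sees that
\begin{equation}\label{gamma}
|G|\le L(|\xi|+\lambda)^{p-2}\lambda\quad\text{implies}\quad\gamma(\xi,G)\le C_L(|\xi|+\lambda)^{p-2}\lambda^2 .
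\end{equation}

\begin{lemma}\label{energy}
Let $y=(\xi,\tau)\in X_{p'}(\T)$, and let $d(y)=D+G$ with $D,G\in L^{p'}$. There is exactly one admissible $\zeta=(\eta,\sigma)\in X_{p'}$ such that $\bar\eta=0$ and $d(y+\zeta)=D$. It satisfies
\begin{equation}\label{en}
\int|\eta|^p\le C\int\gamma(\xi,G).
\end{equation}
The same holds with the condition $\bar\eta=0$ replaced by $\bar\sigma=0$.
\end{lemma}

\begin{proof}
Minimize $\int\big(\frac1p|\xi+\eta|^p+(D-\tau)\cdot\eta\big)$ among the $\eta\in L^p$ such that $(\eta,0)$ is admissible. Impose $\bar\eta=0$ in the first case, and no condition on $\bar\eta$ in the second. Put
\[\sigma=A(\xi+\eta)+D-\tau=A(\xi+\eta)-A(\xi)-G.\]
The Euler--Lagrange equation says that $(\eta,\sigma)$ is admissible, and that $\bar\sigma=0$ in the second case. Admissible fields in $X_{p'}$ satisfy $\int\eta\cdot\sigma=\bar\eta\cdot\bar\sigma$. Together with \eqref{mono}, this gives uniqueness and
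\[c\int(|\xi|^{p-2}|\eta|^2+|\eta|^p)\le\int G\cdot\eta.\]
Young's inequality, applied at each point with whichever of the two terms is convenient, yields \eqref{en}.
\end{proof}

Suppose that $z'=(\xi+\eta,\tau')$ has defect $D$, where $|D|\le[z]$ and $z=(\xi,\tau)$. If $q>1$, then \eqref{size} and Young's inequality give
\begin{equation}\label{newE}
E_q(z')\le C_\theta|D|\,[z]^{q-1}+\theta|\eta|^r\qquad\text{for every }\theta>0.
\end{equation}
The following estimate is the core of the paper.

\begin{lemma}\label{inmeasure}
Let $q>1$ be rigid. For every $\eps>0$ there exists $C_\eps$ such that
\begin{equation}\label{R}
|\{|\xi|>1\}|\le\eps+C_\eps\int E_q(z)
\end{equation}
for every admissible $z=(\xi,\tau)\in X_{p'}(\T)$ with $\bar\xi=0$.
\end{lemma}

\begin{proof}
Let $f=QE_q$, $\omega(\xi)=\min\{1,|\xi|^{2-p}\}$, and $g=Q(E_q+\omega)$. We first show that $g(0)>0$.

Let $z$ be smooth and admissible, with $\bar z=0$, and fix a unit vector $b\in V$. Apply the second version of Lemma \ref{energy} to $y=z+(0,b)$, with $D=d(z)$ and $G=b$. The field $z'=y+\zeta$ is admissible, has mean $(\bar\eta,b)$ and defect $d(z)$, and
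\[\|\eta\|_p^p\le C\int\omega(\xi)\le C.\]
By Lemma \ref{env} and \eqref{newE},
\[
f(0,b)-C\|\eta\|_p\le f(\bar\eta,b)\le\int E_q(z')\le C\int E_q(z)+\|\eta\|_p^r .
\]
Since $f(0,b)>0$ by Lemma \ref{positive}, the integral $\int(E_q(z)+\omega(\xi))$ is bounded below by a positive constant. Thus $g(0)>0$.

Write $\rho=[z]^{1/(p-1)}$. If $\rho\le1$, then $g(z)\le g(0)+C\rho$ by Lipschitz continuity. If $\rho>1$, then either $|\xi|^{p-1}\ge[z]/4$, and $\omega(\xi)\le C\rho^{2-p}$; or $|d(z)|\ge[z]/2$, and $\omega(\xi)\le1\le2E_q(z)$. Altogether,
\[
g(z)\le g(0)\chi_{\{\rho\le1\}}+C\min\{\rho,\rho^{2-p}\}+CE_q(z).
\]
Also, $g(0,\tau)\ge g(0)-C|\tau|$ for all $\tau$, because $g$ is nonnegative and locally Lipschitz.

Now let $z$ be as in the statement, and set $I=\int E_q(z)$. Lemmas \ref{env} and \ref{positive} give $|\bar\tau|\le CI^{1/q}$. The inequality $g(0,\bar\tau)\le\int g(z)$ therefore implies that
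\[
g(0)\,|\{\rho>1\}|\le C\int\min\{\rho,\rho^{2-p}\}+C(I+I^{1/q}).
\]
Apply this to $\delta_{2^j}z$, for $j=1,\dots,J$, and average over $j$. Since $p>2$, the sum $\sum_j\min\{2^j\rho,(2^j\rho)^{2-p}\}$ is bounded independently of $\rho$ and $J$. Hence
\[|\{|\xi|>1\}|\le C/J+C_J(I+I^{1/q}),\]
and \eqref{R} follows by Young's inequality.
\end{proof}

\begin{lemma}\label{stable}
Let $q>1$ be rigid and let $Z\in L^\infty(\T,V\times V)$. Let $\{z_j\}$ be a bounded sequence of admissible fields in $X_q(\T)$ such that $d(Z+z_j)\to0$ in $L^q$. Then a subsequence converges in measure to an admissible field $z\in X_{p'}$ with $Z+z\in K$ a.e.
\end{lemma}

\begin{proof}
Pass to a subsequence, and modify $z_j=(\xi_j,\tau_j)$ by a sequence tending to $0$ in $X_q$. We may then assume that $z_j$ is smooth and that $\bar\xi_j=\xi_0$ is independent of $j$. Set $D_j=d(Z+z_j)$.

By \eqref{mono}, the defect of $(\xi_j-\xi_0,\tau_j)$ differs from $D_j$ by at most $C(1+|\xi_j|)^{p-2}$. Lemma \ref{energy} and \eqref{gamma} provide an admissible field $z_j'=(\xi_j',\tau_j')\in X_{p'}$ with
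\[\bar\xi_j'=0,\qquad d(z_j')=D_j,\qquad\|\xi_j'-\xi_j\|_p\le C.\]
Here we used that $p-2<r$. Thus $\{z_j'\}$ is bounded in $X_q$, and $\int E_q(z_j')\to0$ by H\"older's inequality. Lemma \ref{inmeasure}, applied to $\delta_tz_j'$ for every $t>0$, shows that $\xi_j'\to0$ in measure.

By Lemma \ref{energy}, there is an admissible $z=(\xi,\tau)\in X_{p'}$ with $\bar\xi=\xi_0$ and $Z+z\in K$. Let $z^\flat=(\xi^\flat,\tau^\flat)$ be a mollification of $z$, and let $\beta$ be the first component of the bounded field $Z+z^\flat$. Then
\[
d(Z+z^\flat+z_j')=D_j+d(Z+z^\flat)+G_j,\qquad G_j=A(\beta)+A(\xi_j')-A(\beta+\xi_j').
\]
The functions $G_j$ tend to $0$ in measure. By \eqref{mono} and \eqref{gamma}, $\gamma(\beta+\xi_j',G_j)\le C(1+|\xi_j'|)^{p-2}$, with $C$ depending on $\|\beta\|_\infty$. The right-hand side is uniformly integrable, so $\int\gamma(\beta+\xi_j',G_j)\to0$.

By uniqueness, the correction of $Z+z^\flat+z_j'$ with defect $D_j$ is $Z+z_j$. Hence \eqref{en} gives
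\[
\limsup_{j\to\infty}\|\xi_j-\xi^\flat-\xi_j'\|_p^p\le C\int|d(Z+z^\flat)|^{p'},
\]
with $C$ independent of $z^\flat$. The right-hand side tends to $0$ as $z^\flat\to z$. So $\xi_j\to\xi$ in measure. Since $D_j\to0$, also $\tau_j\to\tau$ in measure.
\end{proof}

The next two lemmas concern the a priori estimate
\begin{equation}\label{AP}
\int[z]^s\le C\int|d(z)|^s\qquad\text{for all admissible }z\in X_s(\T)\text{ with }\bar z=0 .
\end{equation}
By mollification, it suffices to prove it for smooth $z$. It holds for $s=p'$, since then $\int\xi\cdot\tau=0$, and so $\int|\xi|^p=-\int d(z)\cdot\xi$.

\begin{lemma}\label{apriori}
If $q>1$ is rigid, then \eqref{AP} holds for every $s\in(q,p')$.
\end{lemma}

\begin{proof}
By \eqref{mono} and \eqref{trunc}, there is a constant $L\ge1$ such that every difference $w=z-z_\lambda$, with first component $\xi_w$, satisfies
\begin{equation}\label{L}
|d(w)-d(z)|\le(L-1)(|\xi_w|+\lambda)^{p-2}\lambda .
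\end{equation}
Fix $\lambda,\eps\in(0,1)$. For $z=(\xi,\tau)\in V\times V$, let $D(z)$ be the vector with the direction of $d(z)$ and length
\[|D(z)|=\big(|d(z)|-L(|\xi|+\lambda)^{p-2}\lambda\big)_+ .\]

Let $z$ be smooth and admissible, with $\bar z=0$. Apply Lemma \ref{energy} with $D=D(z)$. By \eqref{gamma},
\[\|\eta\|_p^p\le C\int(|\xi|+\lambda)^{p-2}\lambda^2.\]
Use \eqref{R} for the corrected field, and then \eqref{newE} with $\theta=\eps/C_\eps$. Since $\|\eta\|_r^r\le1+\|\eta\|_p^p$ and $|\{|\eta|>1\}|\le\|\eta\|_p^p$, we obtain
\[
|\{|\xi|>2\}|\le2\eps+C\int(|\xi|+\lambda)^{p-2}\lambda^2+C_\eps\int|D(z)|\,[z]^{q-1},
\]
where $C$ is independent of $\eps$ and $\lambda$. Choose a continuous function $\chi$ on $V$ with $\chi_{\{|\xi|\ge3\}}\le\chi\le\chi_{\{|\xi|>2\}}$, and define
\[
\Psi(z)=2\eps+C(|\xi|+\lambda)^{p-2}\lambda^2+C_\eps|D(z)|\,[z]^{q-1}-\chi(\xi).
\]
We have shown that $Q\Psi(0)\ge0$. This information can be localized. If $w$ is bounded and admissible, has mean zero and vanishes outside a set $O$, then Lemma \ref{env}(ii) gives
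\[Q\Psi(0)\le(1-|O|)Q\Psi(0)+\int_O\Psi(w).\]
Hence $\int_O\Psi(w)\ge0$.

Take $w=z-z_\lambda$ and $O=\{H>\lambda\}$, with $\lambda$ so small that $[z_\lambda]\le1$. On $O$ we have $[w]\le CH^{p-1}$, and \eqref{L} gives $|D(w)|\le(|d(z)|-\lambda^{p-1})_+$. Writing $d=d(z)$, we infer that
\[
|\{|\xi|>4\}|\le2\eps|\{H>\lambda\}|+C\lambda^2\int_{\{H>\lambda\}}H^{p-2}+C_\eps\int_{\{|d|>\lambda^{p-1}\}}|d|\,H^{(p-1)(q-1)} .
\]
Let $m=s(p-1)$, so that $r<m<p$. Apply the last inequality to $\delta_{1/t}z$, for which $H$ is replaced by $H/t$. Multiply by $t^{m-1}$, and integrate over $t>0$. The result is
\[
\int|\xi|^m\le C\big(\eps\lambda^{-m}+\lambda^{p-m}\big)\int H^m+C_{\eps,\lambda}\int|d|^{1+s-q}H^{(p-1)(q-1)} .
\]
Choose first $\lambda$ and then $\eps$ small, and apply Young's inequality to the last term. The integrals of $H^m$ can then be absorbed, owing to \eqref{H} and \eqref{size}.
\end{proof}

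The following self-improving property is proved by the method of \cite{Le}.

\begin{lemma}\label{open}
If \eqref{AP} holds for some $s\in(1,p']$, it also holds for all smaller exponents sufficiently close to $s$.
\end{lemma}

\begin{proof}
Let $z\ne0$ be smooth and admissible, with $\bar z=0$. Set $m=s(p-1)$ and $d=d(z)$. Estimate \eqref{AP} for $z_\lambda$ gives
\[
\int_{\{H\le\lambda\}}[z]^s\le C\int_{\{H\le\lambda\}}|d|^s+C\lambda^m|\{H>\lambda\}| .
\]
Multiply by $\alpha\lambda^{-1-\alpha}$, with $\alpha>0$ small, and integrate over $\lambda>0$. Put $s_1=s-\frac\alpha{p-1}$. Since $|d|\le CH^{p-1}$,
\[
\int[z]^sH^{-\alpha}\le C\int|d|^{s_1}+C\alpha\int H^{m-\alpha}.
\]
Furthermore, $[z]^{s_1}\le\eps H^{m-\alpha}+\eps^{-1}[z]^sH^{-\alpha}$ for $\eps\in(0,1)$. Combine these inequalities with \eqref{H}, choosing first $\eps$ and then $\alpha$ small.
\end{proof}

Our last lemma enables us to pass to the limit in the nonlinearity.

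\begin{lemma}\label{compact}
Let $q>1$ be rigid and let $q<s<p'$. Let $U\subset\R^n$ be bounded and open, and let $Z\in X_s(U)$. If admissible fields $z_j$ converge weakly to $z$ in $X_s(U)$, and $d(Z+z_j)\to0$ in $L^s(U)$, then $z_j\to z$ in measure. In particular, $Z+z\in K$ a.e.
\end{lemma}

\begin{proof}
Along a subsequence, $\min\{|z_j-z|,1\}$ converges weakly to a function $\ell$, and $[z_j]^s\,dx$ converges weakly to a measure $\Theta$. It suffices to show that $\ell=0$ a.e.

Let $x_0$ be a Lebesgue point of $\ell$, and of $z$ and $Z$ in the norm of $X_s$, at which $\Theta$ has finite upper density. Almost every point has these properties. Let $\rho_i\to0$, and set
\[y_i(x)=Z(x_0)+z_{j_i}(x_0+\rho_ix)\quad\text{for }x\in(0,1)^n,\qquad y_0=Z(x_0)+z(x_0).\]
The fields $y_i$ are admissible. If $j_i\to\infty$ fast enough, they are bounded in $X_s$ and converge weakly to $y_0$. Moreover, $d(y_i)\to0$ in $L^s$ and $\int\min\{|y_i-y_0|,1\}\to\ell(x_0)$.

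Let $\chi\in C_c^\infty((0,1)^n)$, $0\le\chi\le1$, and regard $w_i=\chi(y_i-y_0)$ as a field on $\T$. Let $\mathbb P$ act as a Fourier multiplier, with $\mathbb P(0)=0$. Then
\[w_i-\mathbb Pw_i=\bar w_i+\Delta^{-2}(\Delta^2-\B)w_i.\]
By admissibility, $(\Delta^2-\B)w_i$ is a sum of derivatives, of order at most three, of fixed smooth multiples of $y_i-y_0$. Hence $w_i-\mathbb Pw_i\to0$ in $X_s$, by compactness.

Now let $\chi$ depend on $i$, with $|\{\chi\ne1\}|\to0$ slowly enough. The fields $\tilde y_i=y_0+\mathbb Pw_i$ are admissible on $\T$ and have mean $y_0$. Since $q<s$, we have $\tilde y_i-y_i\to0$ in $X_q$. By Lemma \ref{stable}, a subsequence of $\{\tilde y_i\}$ converges in measure, and hence in $L^1$, to an admissible $K$-valued field in $X_{p'}$. By the uniqueness in Lemma \ref{energy}, this field is constant. It therefore equals $y_0$, and $\ell(x_0)=0$.
\end{proof}

\section{Proof of the main results}

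We start with the construction of solutions at a flexible exponent. Here $p>2$.

\begin{proposition}\label{convex}
Let $q>1$ be flexible. Let $\Omega$ be either $\T$ or an open subset of $\R^n$, and let $Z\in X_q(\Omega)$. There exists $\zeta\in X_q(\Omega)$ such that
\[
Z+\zeta\in K\ \text{ a.e.},\qquad\int_\Omega[\zeta]^q\le C\int_\Omega[Z]^q .
\]
The field $\zeta$ is the sum of an absolutely convergent series in $X_q$ of fields $\B\psi_j$, $\psi_j\in C_c^\infty(\Omega)$. It can be chosen with mean zero on each cube of any prescribed dyadic grid.
\end{proposition}

\begin{proof}
Let $y\in X_q(\Omega)$, with $\int_\Omega E_q(y)>0$. Approximate $y$ in $X_q$ by a field $y^\flat$ that is constant on finitely many disjoint dyadic cubes in $\Omega$, finer than the prescribed grid, and vanishes elsewhere. In each of these cubes, insert a rescaled copy of the field given by Lemma \ref{half} for the value of $y^\flat$. The resulting field $\B\psi$ has mean zero on each cube, and
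\[\int_\Omega\big(E_q(y^\flat+\B\psi)+\kappa[\B\psi]^q\big)\le\tfrac12\int_\Omega E_q(y^\flat).\]
In particular, $\B\psi$ stays bounded in $X_q$ as $y^\flat\to y$. Hence, if $y^\flat$ is close enough to $y$,
\[
\int_\Omega E_q(y+\B\psi)\le\tfrac34\int_\Omega E_q(y),\qquad\kappa\int_\Omega[\B\psi]^q\le\int_\Omega E_q(y).
\]
Iterate, starting from $y=Z$. The norms of the increments decay geometrically, and $E_q$ vanishes a.e. on the limit.
\end{proof}

\begin{proof}[Proof of Theorems \ref{exist} and \ref{regimes}]
The two theorems are proved together, in seven steps.

\smallskip\noindent{\bf Step 1.} \emph{Reduction to a problem for admissible fields, with $p>2$.}

If $p>2$, take $\Pi=P$, $Z=(0,F)$ and $z=(\D u,\,A(\D u)-F)$. By Subsection \ref{constraints}, a $W^{1,r}$ solution is the same as an admissible field $z\in X_q$, with $q=r/(p-1)$, such that
\begin{equation}\label{abstract}
Z+z\in K\quad\text{a.e.}
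\end{equation}
and whose first component has mean zero.

If $p<2$, take $\Pi=I-P$, $Z=(F,0)$ and $z=(|\D u|^{p-2}\D u-F,\,\D u)$. The inverse of $\xi\mapsto|\xi|^{p-2}\xi$ is $\xi\mapsto|\xi|^{p'-2}\xi$. So we obtain \eqref{abstract} again, with $p$ replaced by $p'$ and $q$ equal to the original exponent $r$. Now the second component has mean zero.

In both cases we may thus assume that $p>2$, and use the notation of Subsection \ref{pairs}. The original range $(p_0,p)$ corresponds to $q\in(1,p')$. The data $Z$ fill a subspace $Y_q$ of $X_q$, equal to $\{0\}\times L^q$ or to $L^r\times\{0\}$. A specified component of $z$ has mean zero. Weak solutions correspond to $z\in X_{p'}$, and \eqref{CZ} is a consequence of
\begin{equation}\label{CZ2}
\int[z]^q\le C\int[Z]^q .
\end{equation}

\smallskip\noindent{\bf Step 2.} \emph{At a flexible exponent $q>1$, every $Z\in Y_q$ admits a solution satisfying \eqref{CZ2}, and infinitely many solutions altogether. Moreover, \eqref{AP} fails for $s=q$.}

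The first assertion is Proposition \ref{convex}. Next, fix a smooth admissible field $\zeta_0$ with $\bar\zeta_0=0$, both of whose components have nonzero mean on some dyadic cube. Apply the proposition to $Z+t\zeta_0$, for $t\in\R$, with the grid of that cube. We obtain solutions $t\zeta_0+\zeta$ of mean zero, whose means on the cube are different for different values of $t$. For $Z=0$ and $t\ne0$, they contradict \eqref{AP}.

\smallskip\noindent{\bf Step 3.} \emph{There is a least rigid exponent $q_*$, and $1<q_*<p'$. Estimate \eqref{AP} holds for $q_*<s<p'$, and fails for $s=q_*$.}

Estimate \eqref{AP} holds for $s=p'$, and hence for some $s<p'$ by Lemma \ref{open}. Such an exponent is rigid by Step 2. By Lemmas \ref{one} and \ref{half}, the rigid exponents form a relatively closed subset of $[1,p')$ that does not contain $1$. So $q_*$ is well defined, and $q_*>1$. Lemma \ref{apriori} gives \eqref{AP} for $s>q_*$. If \eqref{AP} held for $s=q_*$, then by Lemma \ref{open} it would hold for a smaller exponent. That exponent is flexible, contrary to Step 2.

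We define $r_*$ as the exponent corresponding to $q_*$ through Step 1. All assertions concerning $r<r_*$ follow from Step 2.

\smallskip\noindent{\bf Step 4.} \emph{If $q>q_*$, every solution in $X_q$ satisfies \eqref{CZ2}.}

Otherwise, after dilation, there are solutions $z_j$ with $\int[z_j]^q=1$ whose data tend to $0$ in $X_q$. Then $d(z_j)\to0$ in $L^q$. Apply Lemma \ref{stable} with exponent $q_*$. A subsequence converges in measure, and hence in $L^1$, to an admissible $K$-valued field in $X_{p'}$. One of its components has mean zero, so this field vanishes by the uniqueness in Lemma \ref{energy}. Thus $\bar z_j\to0$ and $d(z_j-\bar z_j)\to0$ in $L^q$. Now \eqref{AP} implies that $z_j\to0$ in $X_q$, a contradiction.

\smallskip\noindent{\bf Step 5.} \emph{If $q>q_*$, solutions exist and are obtained by approximation.}

Let $Z_j\in Y_q$ be bounded fields converging to $Z$ in $X_q$, and let $z_j\in X_{p'}$ be the solutions provided by Lemma \ref{energy}. By Step 4, a subsequence converges weakly in $X_q$ to an admissible field $z$ satisfying \eqref{CZ2}. Since $d(Z+z_j)\to0$ in $L^q$, Lemma \ref{compact} shows that the convergence also takes place in measure, and that \eqref{abstract} holds. Thus $\D u_j\to\D u$ in $L^\rho$ for some $\rho>1$. By Korn's inequality, $\nabla u_j\to\nabla u$ a.e. along a further subsequence. This completes the proofs of Theorems \ref{exist}(i) and \ref{regimes}(i).

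\smallskip\noindent{\bf Step 6.} \emph{If $q\ge q_*$ and $Z$ is bounded, every solution in $X_q$ belongs to $X_{p'}$.}

Apply Lemma \ref{stable}, with exponent $q_*$, to a constant sequence. Theorem \ref{regimes}(ii) follows.

\smallskip\noindent{\bf Step 7.} \emph{If $q=q_*$, the data that admit a solution in $X_q$ form a meagre subset of $Y_q$.}

For $M\in\mathbb N$, let $S_M$ be the set of those $Z\in Y_q$ that admit a solution with $\int[z]^q\le M$. Suppose that the closure of some $S_M$ contains a ball. We may take its center $Z_0$ to be a bounded field. We shall deduce \eqref{AP} with $s=q_*$, in contradiction with Step 3.

Let $z=(\xi,\tau)\ne0$ be smooth and admissible, with $\bar z=0$. Then $d(z)\not\equiv0$, by \eqref{AP} with $s=p'$. Define $Z_1\in Y_q$ as $(0,-d(z))$ or $(A^{-1}(\tau)-\xi,0)$, according to the form of $Y_q$. The field $Z_1$ is bounded, $Z_1+z\in K$, and $[Z_1]\le C|d(z)|$ by \eqref{mono}. After a dilation we may assume that $\int|d(z)|^q=c_0$. Here $c_0>0$ is independent of $z$, and so small that $Z_0+Z_1$ lies in the closure of $S_M$.

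Approximate $Z_0+Z_1$ by elements of $S_M$, and apply Lemma \ref{stable} to the corresponding solutions. By Fatou's lemma, we obtain an admissible field $z'=(\xi',\tau')\in X_{p'}$ with
\[Z_0+Z_1+z'\in K,\qquad\int[z']^q\le M.\]
The field $y=Z_1+z'-(\bar\xi',0)$ differs from the $K$-valued field $Z_0+Z_1+z'$ by a field bounded in terms of $Z_0$ and $M$ only. Hence
\[|d(y)|\le C(1+|\xi_y|)^{p-2},\]
where $\xi_y$ is the first component of $y$. Moreover, $\|\xi_y\|_r\le C$. These constants do not depend on $z$.

By uniqueness, the correction of $y$ with zero defect, given by the first version of Lemma \ref{energy}, is $Z_1+z$. So \eqref{en} and \eqref{gamma} yield $\|\xi-\xi'+\bar\xi'\|_p\le C$. It follows that $\int[z]^q\le C$, and \eqref{AP} holds by homogeneity. This contradiction proves Theorem \ref{exist}(ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{meas}]
Let $w$ be the periodic solution of $-\Delta w=\mu$ with mean zero. Then $\|\nabla w\|_q\le C|\mu|(\T)$ for every $q<\frac n{n-1}$. Let $F$ be the trace-free part of $\nabla w+\nabla w^T$. For divergence-free $\varphi$,
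\[\int F\cdot\D\varphi=\int\nabla w\cdot\nabla\varphi=\int\varphi\cdot d\mu.\]
If $p\ne2$, apply Theorem \ref{exist}(i), after slightly increasing $r$ in case $r=r_*$. If $p=2$, the problem is linear and the multiplier theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{domains}]
If $r<r_*$, apply Proposition \ref{convex} in $\Omega$, or in $\R^n$. By Subsection \ref{constraints}, each term of the series consists of a field $\D u_j$, with $u_j$ smooth and compactly supported, and of a field orthogonal to every $\D\varphi$. By Korn's inequality, the series $\sum\nabla u_j$ converges in $L^r$. Its sum is the gradient of the required solution.

Let $r>r_*$ and $F\in L^{r/(p-1)}(\R^n,V)$. Restrict $F$ to $(-j,j)^n$, extend it periodically, and solve the resulting problem by Theorem \ref{exist}. The constant in \eqref{CZ} does not depend on the period, by scaling. After subtracting constants, a subsequence of the solutions converges weakly in $W^{1,r}_{\rm loc}(\R^n)$. The limit satisfies \eqref{CZ}, and it is a solution by Lemma \ref{compact}.

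Finally, consider case (L) with $r>r_*$ and $\Omega=(0,\frac12)^n$. Extend $F$ periodically in such a way that $F(S_ix)=-F(x)S_i$ for every coordinate reflection $S_i$. Approximate $F$ by bounded functions with the same symmetry. By uniqueness, the corresponding weak solutions are odd in each variable. So is their limit, given by Theorem \ref{regimes}(i), which therefore belongs to $W^{1,r}_0(\Omega)$.
\end{proof}

\end{document}
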